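\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\conv}{conv}

\title{A heat semigroup characterization of BV functions\\ on Liouville quantum gravity surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $\gamma\in(0,2)$, the heat content of Liouville Brownian motion, divided by $t^{1-1/d_\gamma}$, $\Gamma$-converges in probability to a deterministic multiple of the total variation defined by the Liouville quantum gravity metric. Here $d_\gamma$ is the dimension of the surface, and no logarithmic or periodic correction is needed. The proof also recovers the distance between two points as the least heat flux through a cut joining them. An example shows that $\Gamma$-convergence cannot be replaced by pointwise convergence.
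\end{abstract}

\tableofcontents

\section{Introduction}

Fix $\gamma\in(0,2)$ and let $h$ be the whole-plane Gaussian free field, with average zero on the boundary of the unit disc $\D$. The formal tensor $e^{\gamma h}|dz|^2$ defines the Liouville quantum gravity (LQG) surface. It carries a volume measure $\mu$, a length metric $D$ of Hausdorff dimension $d=d_\gamma>2$, and the heat semigroup $P_t$ of Liouville Brownian motion. We determine the limit as $t\to0$ of
\[
\mathcal F_t(f)=\frac1{t^{1-1/d}}\int_{\C}P_t(|f-f(x)|)(x)\,d\mu(x).
\]

Let $L^1_c$ consist of the functions in $L^1(\mu)$ that vanish outside a compact subset of $\D$. Convergence in $L^1_c$ means convergence in $L^1(\mu)$ with a common such subset. For a finite family $\mathcal C$ of closed curves, let $\len\mathcal C$ be its total $D$-length and $E(\mathcal C)$ the set of points of odd total winding number. The total variation is defined by approximation, in the manner of Caccioppoli:
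\[
\TV(f)=\inf\Big\{\liminf_{k\to\infty}\sum_j|c_{jk}|\len\mathcal C_{jk}\ :\ \sum_jc_{jk}1_{E(\mathcal C_{jk})}\to f\text{ in }L^1(\mu)\Big\}.
\]
The sums are finite, and all the curves of an approximating sequence lie in one compact subset of $\D$.

\begin{theorem}\label{main}
There is a deterministic constant $\kappa\in(0,\infty)$ such that every sequence of times tending to $0$ has a subsequence $(t_n)$ along which, almost surely, the following holds.
\begin{enumerate}[label=\rm(\roman*)]
\item If $f_n\to f$ in $L^1_c$, then $\liminf_n\mathcal F_{t_n}(f_n)\ge\kappa\TV(f)$.
\item For every $f\in L^1_c$ there are $f_n\to f$ in $L^1_c$ with $\lim_n\mathcal F_{t_n}(f_n)=\kappa\TV(f)$.
\item A uniformly bounded sequence $(f_n)$, supported in one compact subset of $\D$ and with $\sup_n\mathcal F_{t_n}(f_n)<\infty$, is relatively compact in $L^1(\mu)$.
\end{enumerate}
Moreover, almost surely $\TV(f)>0$ for every nonzero $f\in L^1_c$.
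\end{theorem}

In short, $\mathcal F_t$ $\Gamma$-converges in probability to $\kappa\TV$. In particular, $f$ has bounded variation if and only if it is a limit of functions $f_n$ with $\mathcal F_{t_n}(f_n)$ bounded.

\medskip

On a compact Riemannian manifold, Alonso Ruiz and Baudoin \cite{AB} proved that the same integral divided by $\sqrt t$ tends to $2/\sqrt\pi$ times the total variation. Their motivation was that this description of BV needs only a semigroup, and so can be tried on fractals. It is then necessary to know whether a limit exists and what it measures. Theorem~\ref{main} answers both questions for the canonical random fractal surface. The variational formulation is forced. By (i), $\kappa\TV(f)\le\limsup_{t\to0}\mathcal F_t(f)$, but the right side can be infinite when the left is finite (Proposition~\ref{P:fail}).

The method also bears on LQG itself. The survey \cite[Remark 2.9]{DDG} records that no approximation of $D$ based on Liouville Brownian motion was known even to be tight. Theorem~\ref{T:dist} gives one that converges, with an exact power as normalization.

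\medskip

The proof has a probabilistic and an analytic part. Both use the extension of the heat content to cuts with endpoints, obtained by counting Brownian crossings modulo two. The probabilistic part defines $\kappa$ as the best constant in an upper bound for the heat flux by the length, and shows that no cut does better. Its outline is borrowed from the uniqueness proof of Gwynne and Miller \cite{GM}: an extremal constant, coverings by good annuli, and a bump function that forces a geodesic through a shortcut. Counting configurations by means of Cameron--Martin shifts also appears in \cite{DG2}. We add a Peierls estimate over subtrees of the dyadic tree, which loses no logarithm, and a first moment comparison that needs no confluence of geodesics. The analytic part applies covering arguments from geometric measure theory to the level curves of $P_t1_E$.

We do not compute $\kappa$, which depends on the normalization of $D$, and we do not treat $\gamma=2$. The restriction to $\D$ keeps us away from the circle on which $h$ is normalized.

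\medskip

Section~\ref{S:prelim} collects the results that we use, and Section~\ref{S:context} describes earlier work. Sections~\ref{S:prob} and~\ref{S:ana} contain the two parts of the proof. Section~\ref{S:last} treats distances and pointwise limits.

\section{Notations and preliminaries}\label{S:prelim}

The symbols $B(z,r)$, $\diam A$ and $A^\delta$ (the closed $\delta$-neighborhood) are Euclidean. The symbols $B_D$, $\diam_D$, $\len$ and $\mathcal H^1$ refer to $D$. Squares are closed and parallel to the axes. A square $S$ has center $z_S$ and side $r_S$, and $kS$ is the concentric square of side $kr_S$. ``With high probability'' means with probability tending to one.

\subsection{The measure and the metric}

Put $\xi=\gamma/d$ and $Q=2/\gamma+\gamma/2$. General references are \cite{BP,DDG}. The metric is constructed in \cite{DDDF,GM}, and $d>2$ is proved in \cite{DG1}.

\begin{itemize}[leftmargin=1em]
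\item \textbf{Basic properties:} The measure $\mu$ is Radon, has no atoms and has full support. It charges no line, because $\mathbb E\mu^{\otimes3}$ has a density off the diagonals. The metric $D$ is a length metric with the Euclidean topology and compact closed balls \cite{DFGPS}. Two fixed points are almost surely joined by a unique geodesic \cite{MQ}.

\item \textbf{Locality and Weyl scaling:} For open $U$, the measure $\mu|_U$ and the internal metric $D(\cdot,\cdot\,;U)$ are determined by $h|_U$. Adding a continuous function $f$ to $h$ multiplies volume by $e^{\gamma f}$ and length by $e^{\xi f}$, simultaneously for all $f$.

\item \textbf{Change of coordinates:} The pullbacks of $\mu$ and $D$ by $w\mapsto z+rw$ are the measure and metric of $h(z+r\,\cdot)+Q\log r$. Let $h_r(z)$ be the circle average and set
\[
h^S=h(z_S+r_S\,\cdot)-h_{r_S}(z_S),\qquad q_S=r_S^{\xi Q}e^{\xi h_{r_S}(z_S)}.
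\]
Then $h^S$ has the law of $h$. Lengths and masses for $h$ are those for $h^S$ multiplied by $q_S$ and $q_S^d$.

\item \textbf{H\"older bounds:} Let $\diam^\circ A$ be the $D$-diameter of $\overline A$ computed with paths that stay in the interior of $A$, apart from their endpoints. There is $\chi>0$ such that, with a random constant $C$,
\begin{equation}\label{holder}
\mu(A)+\diam^\circ A\le C(\diam A)^\chi
\end{equation}
for all squares and discs $A$ in a given bounded set. For the mass see \cite[Lemma 3.1]{AK}. For the diameter, chain the H\"older bound on $D(u,v;B(u,2|u-v|))$ from \cite[Lemma 3.20]{DFGPS}.

\item \textbf{Crossing distances:} For a fixed square $S$, the variable $D(S,\partial(3S))$ has negative moments of all orders \cite[Proposition 3.1]{DFGPS}.

\item \textbf{Thick points:} For $\mu$-almost every $z$, we have $h_r(z)\sim\gamma\log(1/r)$ and $\mu(B(z,r))=r^{\gamma(Q-\gamma)+o(1)}$ as $r\to0$ \cite[Section 4]{RV}. Circle averages with radii comparable to $r$ and centers at distance $O(r)$ differ by $o(\log(1/r))$, locally uniformly \cite[Proposition 2.1]{HMP}.

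\item \textbf{Markov property:} Given $h$ outside finitely many disjoint discs in $\D$, its restrictions to them are independent zero-boundary fields plus harmonic functions.

\item \textbf{Absolute continuity:} Let $\mathring h$ be the zero-boundary field in $\D$, let $\rho<\rho'<1$, and let $g$ be harmonic with $|g|\le A$ on $B(0,\rho')$. For events $\mathcal G$ determined by the field in $B(0,\rho)$, the Cameron--Martin theorem and the Markov property give
\begin{equation}\label{ac}
\PP[h\in\mathcal G]\to0\iff\PP[\mathring h+g\in\mathcal G]\to0,
\end{equation}
uniformly in $g$ and $\mathcal G$. The same holds for $h+c$ with $|c|\le A$ in place of $\mathring h+g$.
\end{itemize}

For a square $S$ define
\[
m(S)=\sup_{x\in S}\int_S\Big(1+\log^+\frac{r_S}{|x-y|}\Big)d\mu(y)\ \ge\ \mu(S),
\]
which is finite by \eqref{holder}. Since $d>2$, we can fix $\nu$ with $\xi(Q-\gamma)<\nu<\gamma(Q-\gamma)/2$. Call $z\in\D$ \emph{$r_0$-typical} if, for all $r\le r_0$,
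\[
m(S)\le r^{2\nu}\quad\text{and}\quad D(x,y)\ge r^\nu
\]
whenever $S\subset B(z,10r)$ is a square and $x,y\in B(z,10r)$ satisfy $|x-y|\ge r$. Let $\omega(r_0)$ be the mass of the set of points of $\D$ that are not $r_0$-typical.

\begin{lemma}\label{L:typ}
Almost surely $\omega(r_0)\to0$ as $r_0\to0$. For countably many sets $A_j\subset\D$ with $\diam A_j\le r_0$,
\begin{equation}\label{iso}
\mu\Big(\bigcup_j\conv A_j\Big)\le\omega(r_0)+\sum_j(\diam_DA_j)^2.
\end{equation}
In particular, curves of finite length in $\D$ are $\mu$-null.
\end{lemma}

\begin{proof}
By Borel--Cantelli, $D(S,\partial(3S))\ge r_S^{o(1)}q_S$ uniformly over the dyadic squares in $B(0,2)$. At a thick point $z$, the dyadic squares of side in $[r/8,r/4]$ that meet $B(z,10r)$ have $q_S=r^{\xi(Q-\gamma)+o(1)}$. This gives the bound on distances. For the bound on $m$, split the integral at $|x-y|=r^A$ with $A$ large, and use \eqref{holder} on the inner part.

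If $\conv A_j$ contains an $r_0$-typical point and $r=\diam A_j$, then $\mu(\conv A_j)\le r^{2\nu}\le(\diam_DA_j)^2$. This proves \eqref{iso}.
\end{proof}

\subsection{Liouville Brownian motion and heat flux}

\begin{itemize}[leftmargin=1em]
\item \textbf{Dirichlet form:} The form $\mathcal E(u)=\int|\nabla u|^2dx$ on $L^2(\mu)$ is regular, with core $C_c^\infty$ \cite{Ber,GRV,GRV2}. Its semigroup is $P_t$. Its diffusion $X$ is planar Brownian motion, time changed by $\mu$, and is conservative.

\item \textbf{Path measure:} We use the length parameter $\eps=t^{1/d}$. Let $\QQ_\eps=\eps^{1-d}\int\mathbf P_x\,d\mu(x)$, where $\mathbf P_x$ is the law of $(X_s)_{s\le t}$ started at $x$. The restriction of $\QQ_\eps$ to the paths in an open set $U$ depends only on $\mu|_U$. Write $F_\eps=\mathcal F_t$, $F_\eps(E)=F_\eps(1_E)$, and
\[
H_\eps(A)=\QQ_\eps[X\text{ meets }A].
\]

\item \textbf{Chains:} A \emph{chain} $\Gamma$ is a finite sum of segments modulo two. Its boundary $\partial\Gamma$ is the sum of its vertices of odd degree. Almost every path avoids $\partial\Gamma$ and has its endpoints off $\Gamma$, so it has an intersection number $\Gamma\cdot X\in\mathbb Z/2$. The \emph{heat flux} through $\Gamma$ is
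\[
F_\eps(\Gamma)=\QQ_\eps[\Gamma\cdot X=1].
\]
It is subadditive in $\Gamma$ and at most $H_\eps(\Gamma)$. For a bounded polygonal set, $F_\eps(\partial E)=F_\eps(E)$. For open $U$ let
\[
\Phi^U_\eps(x,y)=\inf\{F_\eps(\Gamma):\Gamma\subset U,\ \partial\Gamma=x+y\}.
\]
The flux is continuous in the vertices, because lines are null and points are polar. Such infima are therefore measurable.

\item \textbf{Scaling:} The flux is covariant under the changes of coordinates above. For a constant $q>0$,
\begin{equation}\label{scale}
F_\eps^{\,h+\xi^{-1}\log q}=q\,F^{\,h}_{\eps/q}.
\end{equation}
\end{itemize}

\begin{lemma}\label{L:basic}
\begin{enumerate}[label=\rm(\alph*)]
\item If $v$ is Lipschitz with compact support and $v\ge1$ on a compact set $A$, then $H_\eps(A)\le e\big(\eps^{1-d}\int v^2d\mu+\eps\mathcal E(v)\big)$. In particular $H_\eps(S)\le C(\eps^{1-d}\mu(3S)+\eps)$.
\item If $A$ is compact and $U\supset A$ is open, then $\QQ_\eps[X\text{ meets }A\text{ and }U^c]\le C\eps$. The constant depends only on $(A,U)$ up to similarity.
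\item If $E$ is bounded and $u=P_t1_E$, then $\eps^{1-d}\int(u-1_E)^2d\mu+\eps\mathcal E(u)\le\frac12F_\eps(E)$.
\item Let $v$ be Lipschitz on a square $S$. Let $c$ be its Lebesgue mean, or its constant value on a continuum in $S$ of diameter at least $r_S/10$. Then $\int_S(v-c)^2d\mu\le Cm(S)\int_S|\nabla v|^2dx$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The probability of hitting $A$ by time $t$ is at most $e$ times the $t^{-1}$-equilibrium potential of $A$. The integral of this potential is at most $t$ times the $t^{-1}$-capacity, hence at most $t\mathcal E(v)+\int v^2d\mu$.

(b) Take a cutoff $v$ between $A$ and $U^c$. The Lyons--Zheng decomposition \cite[Section 5.7]{FOT} and Doob's inequality give $\int\sup_{s\le t}|v(X_s)-v(X_0)|^2d\QQ_\eps\le C\eps\mathcal E(v)$.

(c) We have $F_\eps(E)=2\eps^{1-d}\langle1_E,(1-P_t)1_E\rangle$. Use the spectral theorem and the inequality $(1-e^{-s})^2+se^{-2s}\le1-e^{-s}$.

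(d) For the mean, $|v(y)-c|\le C\int_S|\nabla v(w)|\,|y-w|^{-1}dw$. If $T:L^2(S,dw)\to L^2(S,\mu)$ is this integral operator, the kernel of $TT^*$ is at most $C(1+\log^+(r_S/|y-y'|))$. Schur's test gives the claim. In the second case, $c$ differs from the mean by at most $C\|\nabla v\|_{L^2(S)}$, since the continuum has capacity bounded below.
\end{proof}

\section{Bounded variation and the heat semigroup: earlier work}\label{S:context}

\subsection{Manifolds and deterministic fractals}

The link between heat content and perimeter goes back to Ledoux \cite{Led}. The limit formula for all BV functions is proved in \cite{MPPP} for $\mathbb R^n$, in \cite{AB} for compact manifolds, and in \cite{BPP} for finite-dimensional RCD spaces. In each case the space is infinitesimally Euclidean, and the constant is a Gaussian integral.

On fractals, \cite{ABCRST} develops a BV theory under sub-Gaussian heat kernel bounds and a weak Bakry--\'Emery condition. It compares upper and lower limits up to constants. Renormalized BV functionals can in fact oscillate on nested fractals \cite{AB2}. These methods require volume doubling, which LQG lacks.

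\subsection{Liouville quantum gravity}

The Liouville heat kernel was related to $d$ at the level of exponents in \cite{DZZ,DG1}. The leading term of the heat trace sees only the volume \cite{BW}. Berestycki and Klein \cite{BK} study the next term and the heat content of a fixed domain, which lead to KPZ exponents. In Theorem~\ref{main} the boundaries may depend on the field, and this is what brings in the metric.

The metric $D$ is the limit of Liouville first passage percolation \cite{DDDF,GM}, whose normalizing constants are estimated up to logarithmic factors in \cite{DG3}. Tightness of Liouville graph distance is proved in \cite{DD}. The preprint \cite{OAI} announces convergence of the graph distances of FK and spanning-tree maps after a deterministic rescaling. We use none of these approximations, only the properties listed in Section~\ref{S:prelim}.

\section{Probabilistic part}\label{S:prob}

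This section constructs $\kappa$. Proposition~\ref{P:upper} shows that the flux along any path can be made at most $\kappa$ times its length, up to small errors. Proposition~\ref{P:gate} is the matching lower bound for cuts in a fixed region.

\subsection{Covering by good boxes}

A \emph{test} is an event $\mathcal G$ determined by the restriction of a field to $B(0,1/2)$. Its \emph{defect} is $\sup_{c\in\mathbb R}\PP[h+c\notin\mathcal G]$. A square $S$ \emph{passes} the test if $h(z_S+20r_S\,\cdot)+Q\log(20r_S)\in\mathcal G$. We will describe tests directly as properties of $S$. A family of squares is \emph{separated} if the discs $B_S=B(z_S,20r_S)$ are disjoint and contained in $\D$.

\begin{lemma}\label{L:indep}
For every $A>0$ there is $p>0$ with the following property. For a test of defect at most $p$ and a separated family of $k$ squares, the probability that all of them fail is at most $e^{-Ak}$.
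\end{lemma}

\begin{proof}
Condition on the field outside the discs. The rescaled fields are $\mathring h_j+g_j+c_j$, where the $\mathring h_j$ are independent, the $c_j$ are constants, and the $g_j$ are harmonic with $g_j(0)=0$. Put $G_j=\|\nabla g_j\|_{L^2(B(0,3/4))}$.

The variable $(\sum G_j^2)^{1/2}$ is a seminorm of $h$ with mean at most $C\sqrt k$, since the law of $G_j$ is fixed. On the Cameron--Martin space it is bounded by a multiple of the Dirichlet norm, because the discs are disjoint and harmonic extension lowers the energy. By Gaussian concentration there is $M=M(A)$ such that $\sum G_j^2\le M^2k$ outside an event of probability $\frac12e^{-Ak}$.

When this bound holds, at least half of the indices have $G_j\le2M$. These squares fail conditionally independently, with probabilities that tend to zero with $p$ by \eqref{ac}.
\end{proof}

A square $S$ is \emph{regular} if
\begin{equation}\label{reg}
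m(3S)\le Kq_S^d,\quad\mu(S)\ge q_S^d/K,\quad\diam^\circ(3S)\le Kq_S,\quad D(S,\partial(3S))\ge q_S/K.
\end{equation}
This is a test whose defect tends to zero as $K\to\infty$. Two touching regular dyadic squares of equal side have comparable values of $q$, by the first two conditions.

The two \emph{boxes} of a dyadic square $T$ are $101T$ and $111T$. The \emph{ring} of a box $V$ of $T$ consists of the dyadic squares of side $r_T/32$ that meet $\partial V$. Its \emph{collar} is the set of points at sup-norm distance less than $r_T$ from $\partial V$. The collar contains the discs $B_S$ of the ring. Having two boxes allows us to separate nested scales.

\begin{lemma}\label{L:comb}
There is $c_0>0$ such that, among any $M$ distinct dyadic squares, one can select $c_0M$ or more, and one box of each, with pairwise disjoint collars.
\end{lemma}

\begin{proof}
Keeping a fixed fraction, assume that distinct sides have ratio at least $2^{20}$, and that squares of equal side $r$ have centers at sup-norm distance at least $1000r$. Put $\hat T=115T$. The parent of $T$, if any, is the smallest larger square $T'$ of the family with $\hat T'\cap\hat T\ne\emptyset$. This defines a forest, and at least half of its vertices have at most one child. We select those.

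Suppose that $T''$ is smaller than $T$ and that $\hat T''$ meets a collar of $T$. The sets $\hat T'$, for $T'=T''$ and its ancestors smaller than $T$, have connected union of diameter less than $r_T/1000$. They all lie in $\hat T$, so the last of these squares is a child of $T$. If $T$ has at most one child, all such $\hat T''$ therefore lie in a set of diameter less than $r_T$. This set misses one of the two collars of $T$, and we choose that one.
\end{proof}

Given a length $\ell\in(0,1)$, let $r_\ell$ be the largest dyadic number not exceeding $\ell^{3d/\chi+1/\nu}$. Squares of side $r_\ell$ are called \emph{tiny}. By \eqref{holder}, with high probability every square in $B(0,2)$ of side at most $10^4r_\ell$ has mass and $\diam^\circ$ at most $\ell^{2d}$.

\begin{proposition}\label{P:cover}
There are $K$ and $C$ depending only on $\gamma$, and for each $\delta\in(0,1)$ a number $p(\delta)>0$, with the following property. For each $\ell$ fix a test of defect at most $p(\delta)$, and call a square \emph{good} if it is regular and passes this test.

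With high probability as $\ell\to0$, the statement below holds simultaneously for every dyadic $r\ge r_\ell$, every compact $Z\subset B(0,1-200r)$ whose components all have diameter at least $200r$, and every choice of at most two marked points.

Let $R$ be the number of dyadic squares of side $r$ meeting $Z$. There are dyadic squares $T_1,\dots,T_N$ and $S_1,\dots,S_{N'}$ of side at most $r$, all meeting $Z$, and a box $V_i$ of each $T_i$, such that:
\begin{enumerate}[label=\rm(\alph*)]
\item The $T_i$ cover $Z$. Unless $T_i$ is tiny, $V_i$ contains no marked point and its ring consists of good squares with $q_S\le\ell$.
\item The $S_j$ are separated and good, and $q_{S_j}\ge\ell/C$.
\item $N\le CN'+CR\log(1/\ell)$.
\item A separated subfamily of the $T_i$ has at most $\delta N'+CR\log(1/\ell)$ members that fail the test.
\end{enumerate}
\end{proposition}

\begin{proof}
A \emph{forest} consists of $R\ge1$ dyadic roots in $\D$ with a common side $r\ge r_\ell$, and $M$ split squares, each of which is a root or a dyadic child of a split square. The squares \emph{attached} to it are the roots, the children of split squares, and the ring squares of split squares. There are at most $C(M+R)$ of them.

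Put $W=M+R\lceil\log(1/\ell)\rceil$. For given $r,R,M$ there are at most $(4r_\ell^{-2})^R$ choices of roots and $2^{R+4M}$ choices of split squares. Hence at most $C^W$ pairs, made of a forest and a family of attached squares, have a given value of $W$. Fix $\theta>0$. If the defect of a test is small enough, Lemma~\ref{L:indep} and a union bound give, with high probability:
\begin{equation}\label{peierls}
\text{every separated family attached to any forest has at most $\theta W$ failures.}
\end{equation}
We use this for regularity with $\theta=c_0/4$, which fixes $K$. We use it for the given test with $\theta\le c_0/4$ a small multiple of $\delta$, which fixes $p(\delta)$.

Now start from the $R$ squares of side $r$ that meet $Z$. Keep a square if it is tiny or has a box as in (a). Otherwise split it, and continue with those children that meet $Z$. The kept squares are the $T_i$, and $N\le4M+R$.

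At most $C\log(1/\ell)$ split squares have a marked point in one of their boxes. Apply Lemma~\ref{L:comb} to the others. By \eqref{peierls}, at most $c_0W/2$ of the selected rings contain a square that is not good. Each remaining ring contains a square with $q_S>\ell$, since otherwise its square would have been kept. All its members therefore have $q_S\ge\ell/C$. One of them meets $Z$, because the components of $Z$ are larger than the boxes, and we take it as an $S_j$. Thus $N'\ge c_0M/2-CR\log(1/\ell)$. This gives (c), and (d) follows from \eqref{peierls}.
\end{proof}

We record three consequences. First, \eqref{reg} and Lemma~\ref{L:basic}(a) give
\begin{equation}\label{boxes}
\diam_D\partial V_i\le C\ell,\qquad H_\ell(\partial V_i)\le C\ell,
\end{equation}
and for tiny $T_i$ the same bounds hold for the whole box. Second, $Z$ crosses each of the disjoint sets $3S_j\setminus S_j$. If $Z$ is the range of a path $P$, then
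\begin{equation}\label{pay}
\ell N'\le C\sum_jq_{S_j}\le CK\len P.
\end{equation}
Third, suppose that finitely many squares have connected union. Then the boundaries of those that are maximal for inclusion also have connected union, because two intersecting squares that are not nested have intersecting boundaries.

\begin{corollary}\label{C:apriori}
There is $C_0=C_0(\gamma)$ such that, for $\rho<1$ and $\delta>0$, the following holds with high probability as $\eps\to0$. For every path $P$ in $B(0,\rho)$ there is a connected finite union of segments $L\subset P^\delta$ with
\[
H_\eps(L)\le C_0\len P+\delta.
\]
It contains the endpoints of $P$, and $P$ does not meet the unbounded component of $\C\setminus L$.
\end{corollary}

\begin{proof}
Take $\ell=\eps$ and the largest dyadic $r$ with $200r\le\min(\diam P,\delta,1-\rho)$, so that $R\le C(\rho,\delta)$. Apply Proposition~\ref{P:cover} with the trivial test and the endpoints marked. Let $L$ be the union of the boundaries of the maximal boxes, together with a segment from each endpoint to the boundary of a maximal box containing it. Such a box belongs to a tiny square. Then $H_\eps(L)\le CN\eps\le C_0\len P+CR\eps\log(1/\eps)$ by \eqref{boxes} and \eqref{pay}. If $\diam P<400r_\eps$, use instead a single square of side $1000r_\eps$.
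\end{proof}

\subsection{The constant $\kappa$ and the upper bound}

A chain \emph{$\delta$-follows} a path $P$ if it lies in $P^\delta$ and its boundary is the sum of the endpoints of $P$. Call $c\ge0$ \emph{admissible} if there is a deterministic sequence $\eps_k\to0$ with the following property. For all $\rho<1$ and $\delta>0$, with high probability as $k\to\infty$, every path $P$ in $B(0,\rho)$ is $\delta$-followed by a chain with $F_{\eps_k}(\Gamma)\le(c+\delta)\len P+\delta$. Define
\[
\kappa=\inf\{c:\ c\text{ is admissible}\}.
\]
Corollary~\ref{C:apriori} gives $\kappa\le C_0$. The next result passes from one sequence to all small scales. It is the reason why no oscillation occurs.

\begin{proposition}\label{P:upper}
For $\rho<1$ and $\delta>0$ there is $C$ such that, with high probability as $\eps\to0$, every path $P$ in $B(0,\rho)$ is $\delta$-followed by a chain with
\[
F_\eps(\Gamma)\le(\kappa+\delta)\len P+C\eps\log(1/\eps).
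\]
\end{proposition}

\begin{proof}
Let $\delta<1/K$, and let $c<\kappa+\delta$ be admissible along $(\eps_k)$. We will fix a large $k$ and put $\ell=\eps/\eps_k$.

\emph{The test.} For $u,v\in3S$ define
\[
\phi_S(u,v)=C_1\eps+\inf\big\{\QQ_\eps[\Gamma\cdot X=1,\ X\subset5S]:\ \Gamma\subset4S,\ \partial\Gamma=u+v\big\},
\]
where $C_1$ is the constant of Lemma~\ref{L:basic}(b) for $4S$ and the interior of $5S$. This local quantity bounds the infimum of $F_\eps$ over the same chains. Write $w_S=D(S,\partial(3S))$. The square $S$ passes the test if one of the following holds:
\begin{enumerate}[label=\rm(T\arabic*)]
\item $\phi_S\le\delta\ell$ on $3S\times3S$;
\item $\phi_S(u,v)\le(c+\delta)\len P'+\delta\min(\ell,w_S)$ for every path $P'$ in $3S$ with endpoints $u,v$;
\item $w_S\ge\ell/\delta$.
\end{enumerate}

To bound the defect, consider the field $h+\xi^{-1}\log(\theta\ell)$ with $\theta>0$. By \eqref{scale}, this amounts to the field $h+\xi^{-1}\log\theta$ with $(\eps,\ell)$ replaced by $(\eps_k,1)$. If $\theta\ge\Theta$ and $\Theta$ is large, (T3) has probability at least $1-p(\delta)$.

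For the field $h$ and parameter $\eps'$, the variables $\sup\phi_S/(1+\eps')$, $\eps'>0$, are tight. This follows from Corollary~\ref{C:apriori} for small $\eps'$, and from Lemma~\ref{L:basic}(a) otherwise. By \eqref{scale}, there is thus $A$ such that $\sup\phi_S\le A(\theta+\eps_k)$ with probability at least $1-p(\delta)$. This gives (T1) for $\theta\le1/\Theta$, if $\Theta$ and $k$ are large.

Finally, for $1/\Theta\le\theta\le\Theta$, the probability of (T2) tends to one uniformly as $k\to\infty$, by admissibility and \eqref{ac}. We fix $k$ so large that the defect is at most $p(\delta)$. Tiny squares have $\phi_S\le C\eps$ once $\ell^2\le\eps$, so we may also assume that they satisfy (T1).

\emph{The covering.} If $\diam P<400r_\ell$, a segment has flux at most $C\eps$. Otherwise apply Proposition~\ref{P:cover} at length $\ell$, with the endpoints marked and $r$ chosen as in Corollary~\ref{C:apriori}. Then $\ell N\le C\len P+CR\ell\log(1/\ell)$.

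Consider the $T_i$ that satisfy neither (T1) nor (T2). Select greedily, in order of decreasing size, a maximal separated subfamily. Every square under consideration lies in $B(z_T,41r_T)$ for a selected $T$, so the selected boxes cover them all. Each selected square fails the test or satisfies (T3). By Proposition~\ref{P:cover}(d), and because $P$ crosses each $3T\setminus T$, their number $N''$ satisfies
\[
\ell N''\le C\delta\len P+CR\ell\log(1/\ell).
\]
The ring squares of a selected box have $w_S\le K\ell<\ell/\delta$, so they satisfy (T1) or (T2). Any two points on the boundary of that box are therefore joined by a chain of flux at most $C\ell$.

\emph{The chain.} Let $\mathcal V$ be the union of the selected boxes and of the $T_i$ satisfying (T1). Follow $P$ until it first meets a component of $\mathcal V$, jump to its last point in that component, and repeat. Each end of a jump is a boundary point of the component, or an endpoint of $P$. An endpoint lies in no selected box. We realize the jumps along the boundaries of the maximal squares of each component, using (T1) to reach the endpoints. Their total flux is at most $\delta\ell N+C\ell N''$.

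There remain at most $N+1$ pieces of $P$, and they are covered by squares $T_i$ satisfying (T2). From a point in such a square, run along the piece until it reaches $\partial(3T_i)$ or ends, and repeat. A completed step has length at least $w_{T_i}$, so it costs at most $c+2\delta$ times its length. The last step of each piece costs at most $\delta\ell$ more. The total is at most
\[
(c+C\delta)\len P+CR\ell\log(1/\ell),
\]
with $C$ depending only on $\gamma$. Since $\ell=\eps/\eps_k$ with $k$ fixed, the result follows after renaming $\delta$.
\end{proof}

\subsection{Absence of shortcuts}

A \emph{gate} consists of the following sets, all relatively compact in $\D$:
\begin{itemize}[leftmargin=1.5em]
\item a connected finite union $\Omega$ of open rational discs;
\item a finite union $\Omega_0\subset\Omega$ of closed rational discs;
\item two open rational discs $B_1,B_2$ that meet $\Omega$ and have disjoint closures.
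\end{itemize}
We require the existence of two disjoint arcs, the $i$-th of which joins a point of $B_i$ to $\partial B(0,2)$ and avoids $\overline\Omega\cup\overline B_{3-i}$. There are countably many gates.

\begin{proposition}\label{P:gate}
Fix a gate and $\beta>0$. With high probability as $\eps\to0$, every chain $\Gamma\subset\Omega_0$ with $\partial\Gamma=a_1+a_2$ and $a_i\in B_i$ satisfies
\begin{equation}\label{gate}
F_\eps(\Gamma)\ge\kappa\big(D(B_1,B_2)-\diam^\circ B_1-\diam^\circ B_2\big)-\beta.
\end{equation}
\end{proposition}

If \eqref{gate} failed, small copies of the offending configuration would occur along a positive fraction of a geodesic, and $\kappa$ could be lowered. The next lemma, modeled on \cite[Section 5]{GM}, steers a geodesic through the gate. Fix $\rho<1$ with $\overline{B_1\cup\Omega\cup B_2}\subset B(0,\rho)$, and let $(\cdot,\cdot)_\nabla$ be the Dirichlet inner product.

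\begin{lemma}\label{L:force}
Let $\beta',p\in(0,1)$. There are $\zeta,\lambda\in(0,1)$ and finitely many smooth functions $f$ supported in $B(0,4)$, with $\lambda\le e^{\xi f}\le1$ everywhere and $e^{\xi f}=\lambda$ on $B_1\cup\Omega\cup B_2$, with the following property. There is an event $\mathcal R$, determined by $h|_{B(0,6)}$ and of probability at least $1-p$, on which:
\begin{enumerate}[label=\rm(\alph*)]
\item The distance across $B(0,5)\setminus B(0,4)$ is at least $\zeta$. The quantities $\mu(B(0,5))$, $\diam^\circ B(0,5)$ and $|(h,f)_\nabla|$ are at most $1/\zeta$.
\item Let $x,y\notin B(0,6)$ satisfy $D(x,y)\ge D(x,\overline\D)+D(y,\overline\D)$. For one of the functions $f$, every $D_{h+f}$-geodesic from $x$ to $y$ has a subsegment in $B(0,\rho)$ whose endpoints $w_i$ are joined to $B_i$, $i=1,2$, by paths in $B(0,\rho)$ of $D_{h+f}$-length at most $\lambda\beta'$.
\end{enumerate}
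\end{lemma}

\begin{proof}
We impose five conditions in turn, choosing the constants so that each fails with probability at most $p/5$.

\emph{(R1)} The distances across $B(0,3)\setminus\D$ and $B(0,5)\setminus B(0,4)$ are at least $\zeta_0$. The mass and $\diam^\circ$ of $B(0,5)$ are at most $1/\zeta_0$.

\emph{(R2)} Every disc of radius $10\eta_1<1/2$ centered on $\partial B(0,3)$ has $\diam^\circ\le\zeta_0$.

Take a finite $\eta_1$-dense subset of $\partial B(0,3)$. For each ordered pair $e_1,e_2$ in it with $|e_1-e_2|\ge8\eta_1$, extend and thicken the two arcs of the gate. This gives connected finite unions of open discs $\Xi_i$ that meet $B_i$ and satisfy
\[
B(e_i,2\eta_1)\subset\Xi_i\subset B(0,3-\eta_1)\cup B(e_i,2\eta_1).
\]
We choose them so that nonconsecutive terms of the list $\Xi_1,B_1,\Omega,B_2,\Xi_2$ have disjoint closures. The union of the list is called a \emph{tube}. Let $4\eta_2$ be smaller than $\eta_1$, than all distances between nonconsecutive terms, and than the distance from $B_1\cup\Omega\cup B_2$ to $\partial B(0,\rho)$.

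\emph{(R3)} Every tube has $\diam^\circ\le A$, where $A\ge1$. Every path in $B(0,5)$ of diameter at least $\eta_2$ has length at least $1/A$.

Choose $\lambda$ with $10\lambda A<\min(\zeta_0,1/A)$.

\emph{(R4)} Every disc of radius $2\eta_3$ in $B(0,5)$ has $\diam^\circ<\lambda\beta'$, where $\eta_3<\eta_2$.

For each tube $\mathcal U$ choose $f$ with $\lambda\le e^{\xi f}\le1$, such that $e^{\xi f}=\lambda$ on $\mathcal U$ and $f=0$ off $\mathcal U^{\eta_3}$.

\emph{(R5)} $|(h,f)_\nabla|\le1/\zeta$ for all these $f$, where $\zeta\le\zeta_0$.

Part (a) is immediate. For (b), let $\mathbf B=\overline{B(0,3)}$. By (R1),
\begin{equation}\label{gain}
D(x,y)\ge D(x,\mathbf B)+D(y,\mathbf B)+2\zeta_0.
\end{equation}
Let $x',y'$ be points of $\mathbf B$ that are $D$-nearest to $x,y$. By \eqref{gain} and (R2), $|x'-y'|\ge10\eta_1$. Take the tube $\mathcal U$ whose points $e_1,e_2$ are within $\eta_1$ of $x',y'$, and put $D'=D_{h+f}$. The $D'$-diameter of $\mathcal U^{\eta_3}$ is at most $3\lambda A$, so $D'(x,y)<D(x,y)$. A $D'$-geodesic therefore meets $\mathcal U^{\eta_3}$. Let $x'',y''$ be its first and last points there.

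The segment from $x$ to $x''$ has $D$-length $D'(x,x'')\le D(x,\mathbf B)+3\lambda A$. By (R3) it cannot reach $B(0,3-\eta_2)$, so $x''$ is within $2\eta_1+\eta_3$ of $e_1$ or $e_2$. The same holds for $y''$. They cannot be near the same $e_i$: by (R2), that would give $D(x,y)\le D(x,\mathbf B)+D(y,\mathbf B)+6\lambda A+\zeta_0$, contrary to \eqref{gain}.

The segment from $x''$ to $y''$ has $D'$-length less than $1/A$. Its excursions from $\mathcal U^{\eta_3}$ thus have diameter less than $\eta_2$. It can therefore pass between the $\eta_3$-neighborhoods of two terms of the list only if they are consecutive. Hence it visits both $B_1^{\eta_3}$ and $B_2^{\eta_3}$, and a minimal subsegment between them stays within $2\eta_2$ of $B_1\cup\Omega\cup B_2$. Condition (R4) supplies the two short paths.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:gate}]
Suppose the statement is false. Then $\kappa>0$. Let $\mathcal S_\eps$ be the event that \eqref{gate} fails for some chain after the following changes: the flux counts only paths in $\Omega$, and $D(B_1,B_2)$ is replaced by the internal distance in $B(0,\rho)$. This event is determined by the field in $B(0,\rho)$. Both changes make failure easier, so $\PP[h\in\mathcal S_{\eps_k}]$ is bounded below along a sequence $\eps_k\to0$.

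Fix a disc $U\Subset\D$ and distinct points $x,y\in U$. Let $P$ be the geodesic from $x$ to $y$. We consider only dyadic squares with $B_S\subset\D\setminus\{x,y\}$. The constants below do not depend on $x,y,U$, although the $o(1)$ terms may.

\emph{Step 1: squares along the geodesic.} Put $p_0=p(1/2)$ and take any test of defect at most $p_0$. If $P\subset U$, apply Proposition~\ref{P:cover} to $P$ with $x,y$ marked. By \eqref{boxes}, $D(x,y)\le C\ell N'+o(1)$, while $\sum_jq_{S_j}\le KD(x,y)$. Hence there are $c_1,K_1$, depending only on $\gamma$, such that with high probability $P\subset U$ implies
\begin{equation}\label{supply}
\ell\sum_S1_{\mathcal A_S}\ge c_1D(x,y),
\end{equation}
where $\mathcal A_S$ is the event that $S$ is good, meets $P$, and has $\ell/K_1\le q_S\le K_1\ell$.

\emph{Step 2: the test.} Fix $\rho'\in(\rho,1)$. Choose $A$ so that the harmonic part of $h$ in $\D$ is bounded by $A$ on $B(0,\rho')$ with probability at least $1-p_0/2$. By \eqref{ac} there is $p'>0$ such that, given any such harmonic part,
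\[
h+\xi^{-1}\log\theta\in\mathcal S_{\eps_k}
\]
with conditional probability at least $p'$, for all $k$ and all $\theta\in[1/K_1,K_1]$.

Apply Lemma~\ref{L:force} with $p=p_0p'/4$ and $\beta'<\min(1,\beta/(8\kappa K_1))$. Our test asks that $h^S$ satisfy the above bound on its harmonic part, and that
\[
\PP\big[h^S\notin\mathcal R\ \big|\ h^S|_{\C\setminus\D}\big]\le p'/2.
\]
By the Markov property this depends only on $h^S|_{B(0,6)}$. By Markov's inequality its defect is at most $p_0$. From now on
\[
\ell=\eps_k^{\,d},\qquad\eps=\lambda\ell\eps_k,\qquad Y=\big(\Phi^U_\eps(x,y),\,D(x,y),\,D(x,\partial U)\big).
\]

\emph{Step 3: inserting a shortcut.} Let $\mathcal B_S$ be the event that the following hold.
\begin{enumerate}[label=\rm(B\arabic*)]
\item The distance across $B(z_S,5r_S)\setminus B(z_S,4r_S)$ is at least $\zeta\ell/K_1$, and $\diam_DB(z_S,5r_S)\le K_1\ell/\zeta$.
\item The disc $B(z_S,r_S)$ contains a subsegment of $P$ with endpoints $w_1,w_2$, and a chain $\Gamma$ with $\partial\Gamma=a_1+a_2$, such that
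\[
\kappa D(w_1,a_1)+F_\eps(\Gamma)+\kappa D(a_2,w_2)\le\kappa D(w_1,w_2)-\beta\lambda\ell/3.
\]
\end{enumerate}
We claim that, for large $k$ and every closed $\mathcal Y\subset\mathbb R^3$,
\begin{equation}\label{compare}
\PP[\mathcal A_S,\ Y\in\mathcal Y]\le C\,\PP[\mathcal B_S,\ Y\in\mathcal Y^{C\eps_k}].
\end{equation}

Obtain $h'$ by resampling $h$ in $\Delta=B(z_S,r_S)$, given the field outside. On $\mathcal A_S$ we have $D(x,y)\ge D(x,\overline\Delta)+D(y,\overline\Delta)$. This inequality depends only on the field outside $\Delta$, since paths that meet $\overline\Delta$ satisfy it automatically. It therefore holds for $h'$ too. With conditional probability at least $p'/2$ we also have
\[
(h')^S\in\mathcal R,\qquad g:=(h')^S+\xi^{-1}\log(q_S/\ell)\in\mathcal S_{\eps_k}.
\]
In that case let $h''=h'+f((\cdot-z_S)/r_S)$, with $f$ from Lemma~\ref{L:force}(b).

The field $h''$ satisfies (B1). To check (B2), measure its lengths and fluxes in the unit $\lambda\ell$. Its lengths then agree with those of $g$ on the gate, and are at least as large elsewhere. For the subsegment given by the lemma and the chain given by $\mathcal S_{\eps_k}$, we get
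\[
D(w_i,a_i)\le K_1\beta'+\diam_g^\circ B_i,\qquad D(w_1,w_2)\ge D_g(B_1,B_2;B(0,\rho))-2K_1\beta'.
\]
By \eqref{scale} and Lemma~\ref{L:basic}(b), the flux of the chain exceeds its localized flux for $g$ by at most $C\eps_k$. The gain is thus at least $\beta-4\kappa K_1\beta'-C\eps_k\ge\beta/3$, which is (B2).

Each of the changes $h\to h'$ and $h'\to h''$ is confined to a closed disc. Before and after the change, that disc has $D$-diameter at most $C\ell$, and
\[
H_\eps(\text{disc})\le C(\eps^{1-d}\ell^d+\eps)\le C\eps_k.
\]
These bounds follow from \eqref{reg} and Lemma~\ref{L:force}(a). Paths that avoid the disc are unaffected, so $Y$ moves by at most $C\eps_k$. Finally, $h'$ has the law of $h$, there are finitely many $f$, and their Cameron--Martin densities are bounded by Lemma~\ref{L:force}(a). This proves \eqref{compare}.

\emph{Step 4: using the shortcuts.} Let $\mathsf N=\sum_S1_{\mathcal B_S}$. Suppose that a point lies in the discs $B(z_S,r_S)$ of $j$ squares satisfying (B1), whose sides differ pairwise by a factor of at least $4$. Their annuli are disjoint and surround the point, so $j\le(K_1/\zeta)^2$. These discs therefore have bounded overlap, and a fixed fraction of the subsegments in (B2) can be chosen disjoint. In particular $\ell\mathsf N\le CD(x,y)$.

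Replace each chosen subsegment by its chain and two geodesics from $w_i$ to $a_i$. Apply Proposition~\ref{P:upper} to the paths that connect the chains to one another and to $x,y$. The error $C\eps\log(1/\eps)$ per path is $o(\ell)$, and everything stays within $o(1)$ of $P$. On the event $D(x,y)<D(x,\partial U)$ we obtain
\begin{equation}\label{use}
\ell\mathsf N\le C\big(\kappa D(x,y)-\Phi^U_\eps(x,y)\big)_++o(1)
\end{equation}
in probability.

\emph{Step 5: the contradiction.} The laws of $Y$ are tight by Corollary~\ref{C:apriori}. Let $\Pi$ be a subsequential limit. Sum \eqref{compare} over $S$ and use \eqref{supply}, \eqref{use} and $\ell\mathsf N\le CD(x,y)$. For every closed ball $\mathcal Y\subset\{0<y_2<y_3\}$ with $\Pi(\partial\mathcal Y)=0$, this yields
\[
c_1\int_{\mathcal Y}y_2\,d\Pi\le C\int_{\mathcal Y}(\kappa y_2-y_1)_+\,d\Pi.
\]
Hence $y_1\le(\kappa-2c)y_2$ holds $\Pi$-almost everywhere on that open set, with a constant $c\in(0,\kappa/2)$ independent of $x,y,U$. Consequently
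\begin{equation}\label{better}
\PP\big[\Phi^U_\eps(x,y)\ge(\kappa-c)D(x,y),\ \ 2D(x,y)\le D(x,\partial U)\big]\to0\quad\text{as }k\to\infty.
\end{equation}

It remains to see that $\kappa-c$ is admissible along $\eps=\lambda\eps_k^{d+1}$. By the subsequence criterion for convergence in probability, we may assume two things almost surely for large $k$: the event in \eqref{better} fails for each rational $x,y,U$, and Corollary~\ref{C:apriori} holds for each rational choice of its parameters.

Given a compact subset of $\D$ and $\delta>0$, take $s$ so small that each $D$-ball of radius $10s$ centered in that set lies in a rational disc $U\Subset\D$ of diameter less than $\delta/2$. Take a finite rational $\theta s$-net of the set, for $D$. Cut a path into pieces of length $s$, the last one possibly shorter, and move the division points to the net. The distances between consecutive net points add up to at most $(1+2\theta)$ times the length of the path, plus $2\theta s$. Join these points by \eqref{better}, and attach the two endpoints by Corollary~\ref{C:apriori}. For small $\theta$ this is the bound required for admissibility. It contradicts the definition of $\kappa$.
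\end{proof}

\section{Analytic part}\label{S:ana}

By Borel--Cantelli, every sequence tending to zero has a subsequence $(\eps_n)$ along which, almost surely, the conclusions of Section~\ref{S:prob} hold for all large $n$. Precisely, we require Proposition~\ref{P:cover} with $\ell=\eps_n$ and the trivial test, and Corollary~\ref{C:apriori} and Propositions~\ref{P:upper} and~\ref{P:gate} for each gate and each rational choice of parameters. We fix such a realization, and the rest of this section is deterministic. Write $F_n,H_n,\QQ_n$ for the objects with parameter $\eps_n$.

The lower bound and the compactness both follow from one statement about sets.

\begin{proposition}\label{P:sets}
Let $\rho<\rho'<1$, and let $E_n\subset B(0,\rho)$ be Borel sets with $\limsup_nF_n(E_n)\le\Lambda<\infty$. For every $\delta>0$ there are a finite family $\mathcal C$ of closed curves in $B(0,\rho')$ and a subsequence along which
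\[
\mu(E_n\triangle E(\mathcal C))\le\delta,\qquad\kappa\len\mathcal C\le\Lambda+\delta,\qquad\len\mathcal C\le C\Lambda+\delta.
\]
Here $C$ depends only on $\gamma$.
\end{proposition}

\subsection{Level curves}

Each $F_n$ is continuous on $L^1(\mu)$, so we may assume that $E_n$ is polygonal. Multiply the function in Lemma~\ref{L:basic}(c) by a fixed cutoff and approximate it. This gives piecewise affine functions $u_n$ with values in $[0,1]$, supported in a fixed compact subset of $B(0,\rho')$, such that the measures
\[
\sigma_n=\eps_n^{1-d}(u_n-1_{E_n})^2\mu+\eps_n|\nabla u_n|^2dx
\]
have total mass at most $\Lambda+o(1)$.

Choose $s_n\in(1/3,2/3)$ different from the values of $u_n$ at its vertices. Put $E_n'=\{u_n>s_n\}$ and $Z_n=\partial E_n'$. Then $Z_n$ is a finite union of disjoint polygonal Jordan curves, and
\begin{equation}\label{diff}
\eps_n^{1-d}\mu|_{E_n\triangle E_n'}\le9\sigma_n.
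\end{equation}
Let $Z_n^\eta$ be the union of the curves of diameter at least $\eta$, and $G_n^\eta$ the bounded polygonal set with boundary $Z_n^\eta$. Passing to a subsequence, assume that $\sigma_n\to\sigma$ weakly, and that $Z_n^\eta\to\Sigma^\eta$ in the Hausdorff sense for every dyadic $\eta$. These limits may be empty.

Apply Proposition~\ref{P:cover} to a union $Z$ of curves of $Z_n$. For each square $S=S_j$, we have $u_n=s_n$ on a continuum crossing $3S\setminus S$. Since $|1_{E_n}-s_n|\ge1/3$, Lemma~\ref{L:basic}(d) gives
\[
\tfrac19\mu(S)\le2\int_{3S}(u_n-1_{E_n})^2d\mu+Cm(3S)\int_{3S}|\nabla u_n|^2dx.
\]
The square is regular and $q_S\ge\eps_n/C$, so $\sigma_n(3S)\ge\eps_n/C$. Therefore
\begin{equation}\label{energy}
N\eps_n\le C\sigma_n(Z^r)+CR\eps_n\log(1/\eps_n),
\end{equation}
where $Z^r$ is the $r$-neighborhood of $Z$.

\begin{lemma}\label{L:sigma}
Each $\Sigma^\eta$ has finitely many components, and $\Sigma=\bigcup_\eta\Sigma^\eta$ satisfies $\mathcal H^1(\Sigma)\le C\Lambda$.
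\end{lemma}

\begin{proof}
Cover $Z_n^\eta$ using a small fixed $r$. By \eqref{boxes} and \eqref{energy}, there are at most $(C\Lambda+o(1))/\eps_n$ boxes, and their boundaries have $D$-diameter at most $C\eps_n$. In particular their Euclidean diameters tend to zero.

Each $z\in\Sigma^\eta$ is within $o(1)$ of a connected union of these boundaries of diameter at least $\eta$. For small $s$, uniformly in $z$, the ball $B_D(z,2s)$ thus contains at least $s/(C\eps_n)$ of them when $n$ is large. A subset of $\Sigma^\eta$ with mutual distances at least $4s$ therefore has at most $C\Lambda/s$ points. This gives $\mathcal H^1(\Sigma^\eta)\le C\Lambda$.

Every component of $\Sigma^\eta$ has diameter at least $\eta$, so there are finitely many. The sets $\Sigma^\eta$ increase as $\eta$ decreases, which gives the bound on $\Sigma$.
\end{proof}

The next lemma says that the small curves can be discarded.

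\begin{lemma}\label{L:dust}
For small $\eta$, $\limsup_n\mu(E_n\triangle G_n^\eta)\le\omega(\eta)+C\Lambda\eta^\nu$.
\end{lemma}

\begin{proof}
By \eqref{diff} it suffices to estimate the mass of the $\eta$-typical points $z\in(E_n'\triangle G_n^\eta)\setminus Z_n$. Such a point is surrounded by a curve of $Z_n$ of diameter less than $\eta$. Let $J$ be the outermost one, and let $r$ be dyadic with $r\le\diam J<2r$. Choose a dyadic $\varrho$ with $\varrho^\nu\asymp\eps_n^{3/4}$.

Suppose first that $r\ge\varrho$. Cover $J$ starting from squares of side $r/256$, so that $R\le C$. The boundaries of the maximal boxes form a connected subset of $B(z,4r)$ of diameter at least $r$. By typicality and \eqref{energy},
\[
r^\nu\le CN\eps_n\le C\sigma_n(B(z,3r))+C\eps_n\log(1/\eps_n).
\]
The last term is $o(\varrho^\nu)$. A dyadic square $S\ni z$ of side $r$ therefore has $\mu(S)\le r^{2\nu}\le Cr^\nu\sigma_n(7S)$. Summing over these squares and over $r\le\eta$ gives at most $C\eta^\nu\sigma_n(\C)$.

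Suppose now that $r<\varrho$, and let $S\ni z$ be dyadic of side $\varrho$. Let $O$ be the component of $\C\setminus Z_n$ adjacent to $J$ from outside. By the choice of $J$, it has diameter at least $\eta$, and $E_n'$ and $G_n^\eta$ agree on it. The indicator of $G_n^\eta$ has the same value at $z$ and on $O$. Hence $u_n-s_n$ has opposite signs at $z$ and on $O$.

The set $O\cap5S$ contains a continuum of diameter at least $\varrho/2$. If $u_n(z)>s_n$, Lemma~\ref{L:basic}(d) gives
\[
\int_S(u_n-s_n)_+^2\,d\mu\le C\varrho^{2\nu}\eps_n^{-1}\sigma_n(5S)\le C\eps_n^{1/2}\sigma_n(5S).
\]
The other sign is symmetric. The points of this second kind with $|u_n-s_n|>1/6$ thus have total mass $O(\eps_n^{1/2})$. Finally, $\mu\{|u_n-s_n|\le1/6\}\le36\eps_n^{d-1}\sigma_n(\C)\to0$.
\end{proof}

\subsection{Cutting the boundary into short chains}

We use four facts about $\mathcal H^1$ in a metric space.
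\begin{itemize}[leftmargin=1.5em]
\item A continuum $A$ of finite measure is the image of a path of length at most $2\mathcal H^1(A)$. Up to a null set it is a countable union of arcs \cite{AO}, \cite[Section 4.4]{AT}.
\item At almost every $z\in\Sigma$, we have $\mathcal H^1(\Sigma\cap B_D(z,s))\le(2+o(1))s$ \cite[2.10.19]{Fed}.
\item The integral over $s'<s$ of $\#(\Sigma\cap\{D(z,\cdot)=s'\})$ is at most $\mathcal H^1(\Sigma\cap B_D(z,s))$ \cite[2.10.25]{Fed}.
\item A fine cover by closed balls has a disjoint subfamily that either covers almost everything or has infinite sum of diameters \cite[Section 2.2]{AT}.
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{P:sets}]
\emph{Step 1: a family of balls.} Almost every $z\in\Sigma$ is an interior point of an arc in $\Sigma$. For small $s$, both halves of the arc meet the sphere $\{D(z,\cdot)=s\}$. By the density and coarea bounds, there are arbitrarily small $s$ for which this sphere is $\sigma$-null and meets $\Sigma$ in exactly two points $a,b$.

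The ball $V=\{D(z,\cdot)\le s\}$ then satisfies $2s\le\mathcal H^1(\Sigma\cap V)$. The two halves of the arc leave $V$ at $a$ and $b$ and do not return. Follow them to a fixed small circle around $z$, and then radially. This gives disjoint arcs from $a$ and $b$ to $\partial B(0,2)$ that meet $V$ only at their starting points.

Fix a small $\delta_1$. There are finitely many disjoint balls $V_1,\dots,V_I$ of this kind, with centers $z_i$, radii $s^i\le\delta_1$ and points $a_i,b_i$, such that $\mathcal H^1(\Sigma\setminus\bigcup V_i)\le\delta_1$. They satisfy
\begin{equation}\label{radii}
\sum_iD(a_i,b_i)\le\sum_i2s^i\le C\Lambda.
\end{equation}

\emph{Step 2: the remaining parameters.} Put $\delta_2=\delta_1/(I+1)$. For each ball $V$ choose a gate with $a\in B_1$, $b\in B_2$ and $V$ in the interior of $\Omega_0$. The two arcs of Step 1, slightly shortened, show that such gates exist with $B_1,B_2$ arbitrarily small. We choose these discs, and $\beta$, so that the right side of \eqref{gate} is at least $\kappa D(a,b)-\delta_2$.

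Let $N_\tau$ be the closed Euclidean $\tau$-neighborhood of the sphere of $V$. Take $\tau$ so small that $V^\tau\subset\Omega_0$ and $\sigma(N_{3\tau})\le\delta_2$ for each ball. Take a dyadic $\eta<\tau$ for which the bound of Lemma~\ref{L:dust} is less than $\delta_1$.

The compact set
\[
\Sigma^*=\Big(\Sigma^\eta\setminus\bigcup_iB_D(z_i,s^i)\Big)\cup\{a_i,b_i:i\le I\}
\]
has $\mathcal H^1(\Sigma^*)\le\delta_1$. It has finitely many components $\Sigma_j$, since each is a component of $\Sigma^\eta$ or contains some $a_i$ or $b_i$. Choose disjoint open neighborhoods $O_j$ of them with $\sum_j\diam_DO_j\le2\delta_1$.

Around each point $a=a_i$ choose a small disc $\Delta_a$ contained in $B_1\cap N_\tau\cap B_D(z_i,3s^i)$ and in one $O_j$. By \eqref{holder}, it contains a loop of length at most $\delta_2$ that separates $a$ from infinity. Corollary~\ref{C:apriori} turns this loop into a connected set $L_a\subset\Delta_a$, depending on $n$, with $H_n(L_a)\le C\delta_2$. Let $W_a$ be the complement of the unbounded component of $\C\setminus L_a$. It contains a neighborhood of $a$ that does not depend on $n$. We do the same at each $b_i$.

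\emph{Step 3: one chain for each ball.} Fix a ball $V$. For large $n$, the set $Z_n^\eta$ meets its sphere only in the interiors of $W_a$ and $W_b$. The closure $A_n$ of $(Z_n^\eta\cap V)\setminus(W_a\cup W_b)$ is thus a chain with boundary in $L_a\cup L_b$. The numbers of its boundary points in $L_a$ and in $L_b$ have the same parity $\pi\in\{0,1\}$. Along a subsequence, $\pi$ does not depend on $n$.

Let $A_n'$ be the sum of the curves of $Z_n\setminus Z_n^\eta$ that meet $V$, and let $V'$ be polygonal with $V\subset V'\subset V^\tau$. Define
\[
\Gamma_n=A_n+A_n'+\partial\big((E_n\triangle E_n')\cap V'\big)+A_n''.
\]
Here $A_n''$ is a chain in $L_a\cup L_b$, chosen so that $\partial\Gamma_n$ has exactly $\pi$ points in each of $L_a$ and $L_b$. The chain $\Gamma_n$ lies in $V^\tau=V\cup N_\tau$. In the open set $V\setminus N_\tau$ it coincides with $\partial E_n$.

Consider the paths with $\Gamma_n\cdot X=1$. Those that avoid $N_\tau$ start in $V$ and satisfy $\partial E_n\cdot X=1$. Those that meet $N_\tau$ and leave $N_{2\tau}$ have measure $O(\eps_n)$, by Lemma~\ref{L:basic}(b). Each of the others does at least one of the following:
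\begin{itemize}[leftmargin=1.5em]
\item It meets $L_a\cup L_b$. These paths have measure at most $C\delta_2$.
\item It starts or ends in $(E_n\triangle E_n')\cap N_{2\tau}$. By \eqref{diff}, these have measure at most $18\sigma_n(N_{2\tau})$.
\item It meets $Z_n\cap N_{2\tau}$. These have measure at most $C\sigma_n(N_{3\tau})+O(\eps_n)$. Indeed, apply Lemma~\ref{L:basic}(a) to $3\varphi\min(u_n,1-u_n)$, where $\varphi$ is a cutoff equal to one on $N_{2\tau}$ and supported in $N_{3\tau}$.
\end{itemize}
When $\pi=1$, Proposition~\ref{P:gate} applies to $\Gamma_n$. For large $n$ we obtain
\[
\pi\kappa D(a,b)\le\QQ_n[\partial E_n\cdot X=1,\ X_0\in V]+C\delta_2.
\]
The balls are disjoint, so summation gives
\begin{equation}\label{sum}
\kappa\sum_i\pi_iD(a_i,b_i)\le\Lambda+C\delta_1.
\end{equation}

\emph{Step 4: the curves.} Let $\tilde A_n^i$ be the chain $A_n$ of $V_i$, extended by segments in $\Delta_{a_i}$ and $\Delta_{b_i}$ from its boundary points to $a_i$ and $b_i$. Its boundary is $\pi_i(a_i+b_i)$. By Hausdorff convergence, the chain $Z_n^\eta+\sum_i\tilde A_n^i$ lies in $\bigcup_jO_j$ for large $n$. Hence each $\Sigma_j$ contains an even number of the points $a_i,b_i$ with $\pi_i=1$.

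Pair these points consecutively along a path of length at most $2\mathcal H^1(\Sigma_j)$ that covers $\Sigma_j$. Add a geodesic from $a_i$ to $b_i$ whenever $\pi_i=1$. The result is a finite family $\mathcal C$ of closed curves with
\[
\len\mathcal C\le\sum_i\pi_iD(a_i,b_i)+2\delta_1.
\]
For small $\delta_1$ it lies in $B(0,\rho')$, and the two length bounds follow from \eqref{radii} and \eqref{sum}.

Modulo two, $Z_n^\eta+\mathcal C$ is a sum of cycles, each lying in one $O_j$ or one $B_D(z_i,3s^i)$. A cycle does not wind around points outside its convex hull. By \eqref{iso},
\[
\mu(G_n^\eta\triangle E(\mathcal C))\le\omega(r_0)+4\delta_1^2+C\Lambda\delta_1,
\]
where $r_0$ is the largest Euclidean diameter of these sets. It tends to zero with $\delta_1$. Together with the choice of $\eta$, this completes the proof.
\end{proof}

\subsection{General BV functions}

\begin{proof}[Proof of Theorem~\ref{main}]
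\emph{Upper bound.} Let $\mathcal C$ have finite length. Cut its curves into finitely many paths of diameter at most $\delta$, and replace each by the chain of Proposition~\ref{P:upper}. The sum of these chains has no boundary, so it bounds a bounded polygonal set $E_n$. We have
\[
E_n\triangle E(\mathcal C)\subset\mathcal C^{2\delta},\qquad\limsup_nF_n(E_n)\le(\kappa+\delta)\len\mathcal C.
\]
The curves are $\mu$-null and $F_n$ is a seminorm. A diagonal argument therefore gives, for every $f\in L^1_c$, a sequence $f_n\to f$ in $L^1_c$ with $\limsup_nF_n(f_n)\le\kappa\TV(f)$ whenever $\TV(f)<\infty$.

\emph{Positivity.} Proposition~\ref{P:sets} with $\Lambda=0$, together with \eqref{iso}, shows that
\begin{equation}\label{zero}
E_n\subset B(0,\rho),\ \ F_n(E_n)\to0\quad\Longrightarrow\quad\mu(E_n)\to0.
\end{equation}
There are curves of finite length with $\mu(E(\mathcal C))>0$. The sets just constructed would contradict \eqref{zero} if $\kappa$ were zero. Hence $\kappa>0$.

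\emph{Lower bound and compactness.} Put $E_s(f)=\{f>s\}$ for $s>0$ and $E_s(f)=\{f<s\}$ for $s<0$. Then
\begin{equation}\label{coarea}
F_n(f)=\int_{\mathbb R}F_n(E_s(f))\,ds.
\end{equation}
Let $|f_n|\le M$, with supports in $B(0,\rho)$, and suppose that $F_n(f_n)\to\Lambda<\infty$ along a subsequence. Divide $[-M,0]$ and $[0,M]$ into intervals of length $\theta$. In the $j$-th interval choose a level $s_{jn}$ at which the integrand of \eqref{coarea} is at most its mean. Then $f_n$ is uniformly within $\theta$ of $\theta\sum_j\operatorname{sgn}(s_{jn})1_{E_{s_{jn}}(f_n)}$.

Pass to a subsequence along which the fluxes of these sets converge, and apply Proposition~\ref{P:sets} for each $j$. We obtain $g=\theta\sum_j\pm1_{E(\mathcal C_j)}$, with curves in a fixed $B(0,\rho')$, and a further subsequence along which
\[
\|f_n-g\|_{L^1(\mu)}\le\theta(\mu(\D)+1),\qquad\kappa\,\theta\sum_j\len\mathcal C_j\le\Lambda+\theta.
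\]
Letting $\theta\to0$ along nested subsequences proves (iii), and (i) for uniformly bounded sequences. Truncation decreases $F_n$, and $\rho'$ does not depend on $M$, so (i) holds in general. With the upper bound, this gives (ii).

Finally, if $\TV(f)=0$, apply \eqref{coarea} and \eqref{zero} to the sequence in (ii). Almost every $E_s(f)$ is then null, so $f=0$.
\end{proof}

\section{Distances and pointwise limits}\label{S:last}

The same argument applies to cuts with two endpoints, and recovers the metric from the heat flow.

\begin{theorem}\label{T:dist}
Let $U\Subset\D$ be an open disc and $x,y\in U$. On the event that the geodesic from $x$ to $y$ lies in $U$,
\[
\Phi^U_\eps(x,y)\longrightarrow\kappa D(x,y)\qquad\text{in probability as }\eps\to0.
\]
\end{theorem}

\begin{proof}
The upper bound is Proposition~\ref{P:upper}, applied to the geodesic $P$. For the lower bound, work along a subsequence as in Section~\ref{S:ana}. Let $\Gamma_n^0\subset U$ have boundary $x+y$, with $F_n(\Gamma_n^0)\to\Lambda_0<\infty$. Corollary~\ref{C:apriori} gives chains $L_n\subset P^{o(1)}$ with the same boundary and with $H_n(L_n)$ bounded. Then $\Gamma_n^0+L_n=\partial E_n$, where $E_n\subset U$ and $F_n(E_n)$ is bounded.

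Repeat the proof of Proposition~\ref{P:sets} with these changes. Replace $Z_n^\eta$ by $Z_n^\eta+L_n$, and $\Sigma^\eta$ by $\Sigma^\eta\cup P$. Add to $\sigma_n$ the restriction to $\overline\D$ of $\QQ_n[X_0\in\cdot\,,\ X\text{ meets }L_n]$. Choose the balls so that they avoid $x$ and $y$.

In Step 3, the chain of a ball $V$ now coincides with $\Gamma_n^0$ in $V\setminus N_\tau$. The only new error comes from paths in $N_{2\tau}$ that meet $L_n$, and the added measure controls it. Hence \eqref{sum} holds with $\Lambda_0$ in place of $\Lambda$.

In Step 4, the points $x,y$ take part in the pairing. They are the only vertices of odd degree in the resulting union of paths, which therefore connects them. Thus $\kappa D(x,y)\le\Lambda_0+C\delta_1$, and $\delta_1$ is arbitrary.
\end{proof}

We end by showing that the pointwise statement of \cite{AB} is false on LQG.

\begin{proposition}\label{P:fail}
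Almost surely there is $f\in L^1_c$ with $\TV(f)<\infty$ and $\limsup_{t\to0}\mathcal F_t(f)=\infty$.
\end{proposition}

\begin{proof}
Let $S=[-1/2,1/2]^2$. Fix $A$ such that, with positive probability, $m(S)\le A$ and both $B(0,1/8)$ and $S\setminus B(0,3/8)$ have mass at least $1/A$. These conditions survive if the field is lowered inside the annulus $\{1/8<|z|<3/8\}$. By the Cameron--Martin theorem, for each $k$ there is positive probability that, in addition, a closed curve $\mathcal C$ of length at most $4^{-k}$ winds once around this annulus.

For $E=E(\mathcal C)$ and any constant $c$, we have $\int_S(1_E-c)^2d\mu\ge1/(4A)$. Lemma~\ref{L:basic}(c) and (d), the latter extended by density, give $F_1(E)\ge c_A>0$, independently of $k$.

The map $h\mapsto h(\cdot/2)-h_{1/2}(0)$ preserves the law of $h$ and is mixing, since its correlations decay. Each of the above events therefore occurs at infinitely many dyadic scales $r$. Moreover $r^{\xi Q}e^{\xi h_r(0)}\to0$. By \eqref{scale} we find nested sets $E_k=E(\mathcal C_k)$ and numbers $q_k\le4^{-k}$ with
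\[
\len\mathcal C_k\le4^{-k}q_k,\qquad\mu(E_k)\le Aq_k^d,\qquad F_{q_k}(E_k)\ge c_Aq_k.
\]
The function $f=\sum_{k\ge1}2^kq_k^{-1}1_{E_k}$ belongs to $L^1_c$ and has $\TV(f)\le1$. Since the sets are nested, \eqref{coarea} gives $F_{q_k}(f)\ge c_A2^k$.
\end{proof}

\end{document}
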